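\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ess}{ess}

\title{A Decision Procedure for Cubic Diophantine Equations\\ in Many Unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that decides whether a cubic equation has an integer solution, provided that no linear change of variables reduces it to fewer than 22 unknowns.

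Hilbert's Tenth Problem is solvable in degree two and unsolvable in degree four, and degree three is the one open degree. Our theorem reduces that case to equations in at most 21 unknowns. It also shows that the Davis--Putnam--Robinson--Matiyasevich theorem, for sets of integer tuples, fails in degree three. The classical bound of four is therefore optimal.

Congruences alone do not decide these equations. A theorem of Davenport and Lewis lets us assume that the cubic part vanishes on a rational subspace of dimension six. We then view the equation as a family of linear or quadratic equations. We show that, apart from cases that reduce to finitely many quadratic equations, its solvability is governed by $p$-adic conditions and a Dirichlet character of order at most three.
\end{abstract}

\section{Introduction}

\subsection{Hilbert's Tenth Problem}

Hilbert asked for a procedure that tells whether a polynomial with integer coefficients has an integer zero. By the Davis--Putnam--Robinson--Matiyasevich (DPRM) theorem~\cite{Mat}, every recursively enumerable set of integer tuples is a projection of the set of integer zeros of some polynomial. Some of these sets are not recursive, so no such procedure exists.

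One can then ask which restrictions on the equation restore decidability. A pair $(\nu,\delta)_\Z$ is called \emph{universal} if each recursively enumerable subset of $\N$ has such a representation with at most $\nu$ integer unknowns and degree at most $\delta$. Bayer and David~\cite{BD} verified universal pairs with $\nu=11$ in Isabelle. They close their paper by pointing to the ranges in which nothing comparable is known, the first of which is $\delta=3$.

\subsection{Degree and Essential Unknowns}

Degree three lies between two classical results. Siegel~\cite{Siegel} gave an algorithm for quadratic equations. Skolem~\cite{Skolem} observed that additional unknowns bring every equation down to degree four. This suggests that still more unknowns might bring it down to degree three. We will see that they cannot help.

Unknowns have to be counted with some care, since $x^3+y^3+z^3=114$ is formally an equation in any larger number of them. For $f\in\Q[z_1,\dots,z_n]$, let $\ess(f)$ be the dimension of the $\Q$-span of the partial derivatives of $f$. We call it the number of \emph{essential unknowns}, and we call $f$ \emph{nondegenerate} if $\ess(f)=n$. The vectors $v$ with $\partial_vf=0$ form a rational subspace of dimension $n-\ess(f)$. Hence a computable unimodular substitution turns $f$ into a nondegenerate polynomial in $\ess(f)$ unknowns.

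In degree four, having many essential unknowns is of no use: one can add squares of new unknowns to Skolem's nonnegative quartics without changing their solvability. In degree three, the obvious hope is that congruences decide equations in many unknowns. This is false. Both of the equations
\begin{align}
(2x-1)(1+y_1^2+\dots+y_{21}^2)+y_1&=0, \label{eq:ex1}\\
(7x_1+2)(y_1^2+\dots+y_{20}^2)+x_2^3+x_2^2-2x_2-1&=0 \label{eq:ex2}
\end{align}
are nondegenerate and solvable in every $\Z_p$, but neither is solvable in $\Z$. In~\eqref{eq:ex1}, a variant of an example of Watson, the first term is too large to be cancelled. In~\eqref{eq:ex2}, every prime dividing $x_2^3+x_2^2-2x_2-1$ is $7$ or is congruent to $\pm1$ modulo $7$, so $7x_1+2$ cannot divide this number. An algorithm has to detect obstructions of both kinds.

\subsection{A Positive Answer in Degree Three}

Our main result is the following.

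\begin{theorem}\label{thm:main}
There is an algorithm which, given $\varphi\in\Z[z_1,\dots,z_n]$ of degree at most three with $\ess(\varphi)\ge22$, decides whether $\varphi$ has a zero in $\Z^n$.
\end{theorem}

Only finitely many values of $\nu$ therefore remain open for $\delta=3$.

\begin{corollary}\label{cor:reduction}
Hilbert's Tenth Problem is solvable for all cubic equations if and only if it is solvable for cubic equations in at most $21$ unknowns. In particular, if $(\nu,3)_\Z$ is universal for some $\nu$, then the problem is already unsolvable for cubic equations in $21$ unknowns.
\end{corollary}

For sets of tuples we obtain an unconditional answer to the question of the least degree.

\begin{corollary}\label{cor:degree}
Let $\mathcal A\subset\N$ be recursively enumerable but not recursive. There is no polynomial $F$ of degree at most three, in any number of unknowns, such that
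\[
\mathcal A\times\{0\}^{22}=\{a\in\Z^{23}: F(a,z)=0\text{ for some integer vector }z\}.
\]
Hence four is the least degree in which all recursively enumerable sets of integer tuples have Diophantine representations over $\Z$.
\end{corollary}

Most of the paper is spent on the next statement, from which Theorem~\ref{thm:main} follows quickly.

\begin{theorem}\label{thm:subspace}
There is an algorithm which, given a nondegenerate cubic polynomial $\varphi$ in $n\ge18$ unknowns and a six-dimensional rational subspace on which its cubic part vanishes, decides whether $\varphi$ has an integer zero.
\end{theorem}

We do not settle the cubic problem in $3$ to $21$ essential unknowns. In particular, we say nothing new about sums of three cubes.

\section{Related Work}

On the negative side, Matiyasevich and Jones~\cite{Jones} reached nine natural unknowns, and Jones gave a quartic in $58$ natural unknowns. Over $\Z$, Sun reached eleven unknowns~\cite{Sun11} and then nine~\cite{Sun9}, and he reports in~\cite{SunQ} a joint result with Xie that reaches five. Degree bounds for eleven unknowns appear in~\cite{BD,BDHMS}. All of these constructions have degree at least four.

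On the positive side, quadratic equations are decidable~\cite{Siegel,GS}, and so are cubic equations in two unknowns, by work of Baker and Coates~\cite{BC}. The recent accounts~\cite{Grechuk,GR} list the cubic problem in three or more unknowns as open.

The closest earlier work comes from analytic number theory. For a cubic form $C$ in $n$ variables, let $h(C)$ be the least codimension of a rational subspace on which $C$ vanishes. Davenport and Lewis~\cite{DL} proved that congruences decide a cubic equation whose cubic part has $h(C)\ge17$, and Bernert~\cite{Bernert} lowered $17$ to $14$. Watson~\cite{W67} proved the same conclusion for nondegenerate equations with $n\ge15$ and $4\le h(C)\le n-3$. He also studied smaller $h(C)$, in papers on a supplementary congruence condition~\cite{W65} and on reducible cubic parts~\cite{W70}. We have not been able to consult these three papers and do not use them. The solvability criteria in Sections~\ref{sec:fibrations}--\ref{sec:reducible} should be expected to overlap with his. What we claim is a decision procedure that leaves no exceptional family, together with its consequences.

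Our tools are familiar ones. Section~\ref{sec:fibrations} is an elementary instance of the fibration method for integral points (compare~\cite{CTH}). The character condition of Section~\ref{sec:slices} is an explicit integral Brauer--Manin condition in the sense of~\cite{CTX}.

\section{Preliminaries}

\subsection{Conventions and Cited Results}

A polynomial is \emph{locally solvable} if it has a zero in $\Z_p$ for every prime $p$. Equivalently, it has a zero modulo every positive integer. It satisfies the \emph{Hasse principle} if it has an integer zero or is not locally solvable. A $p$-adic zero is \emph{nonsingular} if the gradient is nonzero there. We do not require the gradient to be nonzero modulo $p$. The rank and kernel of a quadratic form are those of its Hessian matrix. ``Almost all'' means all but finitely many.

We rely on three theorems.

\begin{theorem}[Siegel~\cite{Siegel}; see also~\cite{GS}]\label{thm:siegel}
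There is an algorithm that decides whether an integer polynomial of degree at most two has an integer zero.
\end{theorem}

Linear equations and congruences may be added to the input, since they can be removed by substitution.

\begin{theorem}[Davenport--Lewis~\cite{DL}]\label{thm:DL}
A locally solvable cubic polynomial whose cubic part $C$ satisfies $h(C)\ge17$ has an integer zero.
\end{theorem}

\begin{theorem}[Tartakowsky; Watson~\cite{W60}]\label{thm:tart}
Let $q\in\Z[y_1,\dots,y_m]$, $m\ge5$, be a quadratic polynomial with positive definite quadratic part. Then $q-N$ satisfies the Hasse principle for all sufficiently large integers $N$.
\end{theorem}

We also use the following standard facts. A quadratic form in five variables is isotropic over $\Q_p$, and over $\Q$ if it is indefinite (Meyer's theorem; see~\cite{Serre}). An absolutely irreducible hypersurface over $\Q$ has $\F_p$-points outside any given proper subvariety for almost all $p$~\cite{LW}. The first-order theories of $\R$ and of $\Q_p$ are decidable, the latter uniformly in $p$ (Tarski, Ax--Kochen, Ershov; see~\cite{Cohen}). In particular, whenever we show that a polynomial is bounded on a semialgebraic set, a bound can be computed.

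\subsection{Zeros over the $p$-adic Integers}

\begin{lemma}\label{lem:dense}
Let $f\in\Q[z]$ be irreducible and let $g\in\Q[z]$ not be divisible by $f$. Then every nonsingular zero of $f$ in $\Z_p^n$ is a limit of nonsingular zeros at which $g\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\partial f/\partial z_n\ne0$ at the given zero. The nearby zeros then form a graph over an open subset of $\Z_p^{n-1}$. The ideal $(f,g)$ contains a nonzero polynomial in $z_1,\dots,z_{n-1}$, and this polynomial cannot vanish on an open set.
\end{proof}

The next lemma goes back to Davenport and Lewis~\cite{DL}.

\begin{lemma}\label{lem:smooth}
Let $\varphi$ be a nondegenerate cubic polynomial in $n\ge15$ unknowns whose cubic part $C$ has a nontrivial rational zero. Then every zero of $\varphi$ in $\Z_p^n$ is a limit of nonsingular zeros.
\end{lemma}

\begin{proof}
Move a singular zero to the origin, so that $\varphi=Q+C$ with a quadratic form $Q$ over $\Q_p$.

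Suppose that $Q=0$. It suffices to find one nonsingular zero of $C$ and to scale it. Let $v\ne0$ be a zero of $C$. If it is singular, then $C(w+sv)=C(w)+s\,\partial_vC(w)$, and $\partial_vC\neq0$ by nondegeneracy. Choose $w$ with $\partial_vC(w)\ne0$ and solve for $s$.

Suppose that $Q\ne0$. If $Q(v)=0\ne C(v)$ for some $v$, let $v'$ tend to $v$ with $Q(v')\ne0$. Then $s=-Q(v')/C(v')$ is a simple root of $\varphi(sv')$, and $sv'\to0$.

Otherwise $\varphi(sv)=0$ for all $s$ and all zeros $v$ of $Q$. The gradient at $sv$ is $s\nabla Q(v)+s^2\nabla C(v)$. So we are done unless $\nabla Q$ and $\nabla C$ vanish at every zero of $Q$. In that case $Q$ is anisotropic modulo its kernel $V$, so $V$ has codimension at most $4$. Moreover, $C$ lies in the square of the ideal of $V$. Hence $v\mapsto\partial_v\varphi$ maps $V$ injectively to the space of quadratic forms on $\Q_p^n/V$. This gives $\dim V\le10$ and $n\le14$, a contradiction.
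\end{proof}

\begin{lemma}\label{lem:rank3}
Let $p$ be odd and let $q\in\Z_p[y]$ be a quadratic polynomial whose quadratic part has rank at least $3$ modulo $p$. Then $q$ has a nonsingular zero over $\Z_p$.
\end{lemma}

\begin{proof}
Restrict to a three-dimensional subspace on which the quadratic part is nondegenerate modulo $p$, and complete the square. A nondegenerate ternary form over $\F_p$ takes every value at a nonzero vector. Now apply Hensel's lemma.
\end{proof}

\subsection{Quadratic Equations}

\begin{lemma}\label{lem:quadrics}
A polynomial $q\in\Z[y]$ of degree at most two satisfies the Hasse principle in each of the following cases.
\begin{enumerate}
\item[(a)] Some derivative $\partial_vq$ is a nonzero constant.
\item[(b)] Its quadratic part is indefinite of rank at least $5$.
\item[(c)] Its quadratic part $P$ is positive semidefinite of rank at least $5$, and $q$ takes a value less than $-\Delta(P)$ at a real point. Here $\Delta(P)$ depends only on $P$.
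\end{enumerate}
\end{lemma}

\begin{proof}
(a) In suitable coordinates $q=cy_1+q'(y_2,\dots)$ with $c\ne0$. It suffices to solve $q'\equiv0\pmod c$.

(b) By Meyer's theorem there are coordinates in which $q=y_1\ell(y')+q'(y')$, with $\ell$ of degree one. Let $q$ be locally solvable. About a singular zero, $q$ is a form of rank at least $5$, so every $p$-adic zero is a limit of nonsingular ones. By Lemma~\ref{lem:dense}, for each $p$ there is a zero with $\ell\ne0$. Its $y'$-part can be perturbed freely.

Let $S$ consist of $2$ and the primes modulo which the rank is less than $5$. Choose an integer vector $y_0'$ close to these $y'$-parts for all $p\in S$, and put $\tau=\ell(y_0')\ne0$. The restriction of $q$ to the affine lattice $\ell=\tau$ has a zero over $\Z_p$ for $p\in S$. For $p\notin S$ its rank modulo $p$ is at least $3$, so Lemma~\ref{lem:rank3} gives a zero. The restriction satisfies $\partial q/\partial y_1=\tau$, and (a) applies.

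(c) If (a) does not apply, then $q$ is constant along $\ker P$, so we may assume that $P$ is definite. After an integer translation, $q=q_i-N$, where $q_i$ belongs to a finite list that depends only on $P$. If $\Delta(P)$ is large, so is $N$. Apply Theorem~\ref{thm:tart}.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $A_0$ and $A_1\ne0$ be real quadratic forms. If $A_1$ is indefinite, then so is $A_0+uA_1$ for all large $|u|$. If $\ker A_1\not\subset\ker A_0$, then $A_0+uA_1$ is indefinite for all large $|u|$ of at least one sign.
\end{lemma}

\begin{proof}
The first claim is clear. For the second we may assume that $A_1$ is positive semidefinite. Take $w\in\ker A_1\setminus\ker A_0$. If $A_0(w)=0$, then $w$ is isotropic for $A_0+uA_1$ and not in its kernel, so this form is indefinite. If $A_0(w)\ne0$, give $u$ the opposite sign.
\end{proof}

\section{Structure of the Proof}

From now until Section~\ref{sec:final}, $\varphi$ is a polynomial as in Theorem~\ref{thm:subspace} and $C$ is its cubic part. If $\varphi$ factors over $\Q$, Theorem~\ref{thm:siegel} decides it. So we assume that $\varphi$ is irreducible. It is then absolutely irreducible, because a product of three linear factors has at most three essential unknowns.

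If $\varphi$ has an integer zero, a search will find it. Our task is to certify that there is none.

\begin{definition}
A set $Z\subset\Z^n$ can be \emph{excluded} if we have a procedure that halts whenever $\varphi$ has no integer zero, and halts only if $\varphi$ has no zero in $Z$.
\end{definition}

A finite union of sets that can be excluded can be excluded. Theorem~\ref{thm:subspace} amounts to excluding $\Z^n$. If $\varphi$ satisfies the Hasse principle, this is done by searching for an unsolvable congruence. A set on which $\varphi=0$ reduces to finitely many computable quadratic equations is excluded by Theorem~\ref{thm:siegel}.

The argument has three steps. In Section~\ref{sec:fibrations} we write $\varphi$ as a family of linear or quadratic equations. The family degenerates badly along at most one hyperplane $t=0$, and we prove a Hasse principle for families without such a hyperplane. In Section~\ref{sec:slices} we apply this to the slices $t=\tau$ and decide whether some slice is locally solvable. This detects obstructions like the one in~\eqref{eq:ex2}, and it completes the proof when $C$ is irreducible. In Section~\ref{sec:reducible} we treat reducible $C$. There the slices may be ellipsoids, as in~\eqref{eq:ex1}, and we slice along a quadratic function instead.

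\section{Fibrations}\label{sec:fibrations}

\begin{definition}
Let $\Phi\in\Z[x_1,\dots,x_h,y_1,\dots,y_m]$ have degree at most two in $y$ and any degree in $x$. Write $A(x)$ for its quadratic part in $y$. The polynomials $\Phi(x,\cdot)$ are its \emph{fibers}.
\begin{itemize}
\item $\Phi$ is a \emph{linear fibration} if $A=0$ and $\Phi$ involves $y$. Its \emph{test polynomials} are the coefficients $\partial\Phi/\partial y_j$.
\item $\Phi$ is a \emph{quadric fibration} if $A$ has rank at least $5$ over $\Q(x)$. Its \emph{test polynomials} are the $3\times3$ minors of the Hessian of $A$.
\end{itemize}
A fibration is \emph{primitive} if its test polynomials are coprime in $\Q[x]$.
\end{definition}

A primitive fibration is irreducible over $\Q$. Indeed, a factor that depends only on $x$ would divide all test polynomials, and two factors of degree one in $y$ would give $A$ rank $1$ or $2$.

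\begin{lemma}\label{lem:fix}
Let $\Phi$ be a fibration with $h\ge1$ whose test polynomials have greatest common divisor $t^k$, where $t=ax_1+a_0$, $a\ne0$ and $k\ge0$. Let $\Phi_\xi$ be the result of substituting $x_1=\xi$.
\begin{enumerate}
\item[(i)] For almost all $\xi\in\Z$, the polynomial $\Phi_\xi$ is a primitive fibration of the same type.
\item[(ii)] For almost all $p$ and all $\xi\in\Z_p$ such that $t(\xi)^k$ is a unit, $\Phi_\xi$ has a nonsingular zero over $\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1,g_2,\dots$ be the test polynomials divided by $t^k$. Their common zero set in $\C^h$ has codimension at least two. The same is true of its intersection with almost every hyperplane $x_1=\xi$, inside that hyperplane. The generic rank of $A$ is also preserved for almost all $\xi$. This proves (i).

Regard the $g_i$ as polynomials in $x_2,\dots,x_h$. Their coefficients are polynomials in $x_1$ without a common root, and so they have no common root modulo almost any $p$. For almost all $p$ and every $\xi$, some $g_i$ therefore takes a unit value at a point with $x_1=\xi$. If $t(\xi)^k$ is a unit, the fiber over this point has a nonsingular zero. This is clear for a linear fibration, and it follows from Lemma~\ref{lem:rank3} for a quadric fibration.
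\end{proof}

\paragraph*{The Fibration Theorem}
A primitive vector $v\in\Z^h$ is a \emph{free direction} for $\Phi$ if there is a nonzero $G\in\Q[x]$ with the following property. For each $x\in\Z^h$ with $G(x)\ne0$ there is a sign $\eps$ such that the fiber over $x+\eps uv$ satisfies the Hasse principle for all large integers $u$. For a linear fibration every direction is free.

\begin{theorem}[Fibration Theorem]\label{thm:fibration}
Let $\Phi$ be a primitive fibration with a free direction. If $\Phi$ has a nonsingular zero over $\Z_p$ for every $p$, then it has an integer zero.
\end{theorem}

\begin{proof}
Choose coordinates in which $v$ is the last basis vector of $\Z^h$. By Lemma~\ref{lem:dense}, for each $p$ there is a zero at which some $\partial\Phi/\partial y_j$ is nonzero. By the implicit function theorem, $\Phi_\xi$ has a nonsingular zero over $\Z_p$ for all $\xi$ in a nonempty open subset of $\Z_p$. By Lemma~\ref{lem:fix}(ii), this subset can be taken to be $\Z_p$ for almost all $p$. The Chinese remainder theorem now gives a residue class of integers $\xi$ for which $\Phi_\xi$ has nonsingular zeros over all $\Z_p$.

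If $h>1$, choose $\xi$ in this class such that $\Phi_\xi$ is a primitive fibration and $G(\xi,\cdot)\ne0$, and repeat. We end with a line in direction $v$ on which $G$ does not vanish identically, and a residue class of points on it whose fibers are locally solvable. Far out on one side of the line, these fibers satisfy the Hasse principle.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $\Phi$ be a quadric fibration with $h\geq1$ whose form $A$ does not depend on $x$.
\begin{enumerate}
\item[(i)] Suppose that $A$ is positive semidefinite, $v\in\Z^h$ is primitive and $w\in\R^m$. If $\Phi(x+uv,uw)\to-\infty$ as $u\to+\infty$ for each $x$, then $v$ is free.
\item[(ii)] If $\Phi$ has total degree three, then it has a free direction.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:quadrics}(c). In (ii), every direction is free if $A$ is indefinite. Otherwise we may assume that $A$ is positive semidefinite. Choose a rational vector $(v,w)$ at which the cubic part of $\Phi$ is negative. Then $v\ne0$, and after scaling (i) applies.
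\end{proof}

\paragraph*{Fibering a Cubic}
We now return to $\varphi$.

\begin{lemma}\label{lem:fibering}
After a computable unimodular substitution, $\varphi$ is a fibration whose test polynomials have a greatest common divisor that is constant or a power of a polynomial of degree one. If $C$ is reducible over $\Q$, we can arrange that $\varphi$ is a quadric fibration with $h=1$.
\end{lemma}

\begin{proof}
Let $y$ be coordinates along a rational subspace of dimension $m\ge6$ on which $C$ vanishes, and let $x$ be the other coordinates. Then $\varphi$ has degree at most two in $y$, and the coefficients of $A(x)$ have degree at most one. Let $r$ be the rank of $A$ over $\Q(x)$.

Suppose that $r\ge5$. If an irreducible polynomial $\pi$ divides all $3\times3$ minors, then $A$ has rank at most two modulo $\pi$. The Smith normal form over $\Q[x]_{(\pi)}$ shows that $\pi^{r-2}$ divides every $r\times r$ minor. A nonzero $r\times r$ minor has degree at most $r$, which is less than $2(r-2)$. So there is at most one such $\pi$, and it has degree one.

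For any $r$, choose $x_0\in\Q^h$ at which $A$ has rank $r$, and put $K=\ker A(x_0)$. Then every $A(x)$ vanishes on $K$. Otherwise $A(x_0+s(x-x_0))$ would have rank greater than $r$ for small $s\ne0$.

Suppose that $r\le4$. Then $\dim K\ge2$, and $\varphi$ has degree one along $K$. Taking coordinates along $K$ as the new $y$ makes $\varphi$ a linear fibration. It has at least two test polynomials. They have degree at most two and are linearly independent by nondegeneracy. Their greatest common divisor therefore has degree at most one.

Finally, let $C$ be reducible. We may assume that $x_1$ divides $C$, and we take $h=1$ and $m=n-1\ge17$. For $w\in K$, the derivative $\partial_w\varphi$ is the sum of a polynomial in $x_1$ of degree at most two and a product $(x_1-x_0)\ell(y)$, where $\ell$ is a linear form vanishing on $K$. Such polynomials form a space of dimension $r+3$. Nondegeneracy gives $m-r\le r+3$, so $r\ge7$.
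\end{proof}

\section{Slices and Characters}\label{sec:slices}

If $\varphi(z)=0$ and a prime $p$ divides $t(z)$, then the restriction of $\varphi$ to $t=0$ has a zero modulo $p$. We first describe the primes for which this can happen.

\begin{lemma}\label{lem:character}
Let $\psi$ be a nonconstant polynomial over $\Q$ of degree at most three. One can compute a primitive Dirichlet character $\chi$ of order at most three, and a finite set of primes $S_0$ containing those that divide its conductor or a denominator of $\psi$, with the following properties.
\begin{enumerate}
\item[(i)] If $p\notin S_0$ and $\psi$ has a zero modulo $p$, then $\chi(p)=1$.
\item[(ii)] Let $M$ be a multiple of the conductor, and let $k_0$ be coprime to $M$ with $\chi(k_0)=1$. Then there are infinitely many positive integers $k\equiv k_0\pmod M$ such that $\psi$ has a zero over $\Z_p$ for every $p\mid k$.
\item[(iii)] If $\chi(-1)=-1$, then $\psi=c(\lambda^2+D)$ with $c,D\in\Q$, $D>0$, and a rational polynomial $\lambda$ of degree one.
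\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi$ has an absolutely irreducible factor over $\Q$, then it has a zero over $\Z_p$ for almost all $p$, by~\cite{LW} and Hensel's lemma. We take $\chi=1$, and (ii) is Dirichlet's theorem.

Otherwise $\psi=c\,N_{K/\Q}(\Lambda)$, where $K$ is a field of degree $2$ or $3$ and $\Lambda$ has degree one over $K$. If the conjugates $\Lambda_i$ have a common zero, then they have a rational one, and again we take $\chi=1$. So assume that they have none. Then $\sum c_i\Lambda_i=1$ for computable constants $c_i$ in the Galois closure of $K$. Note that $\psi$ has a zero over $\Z_p$ for almost every $p$ that has a prime of degree one in $K$.

Suppose that $K$ is a cubic field which is not Galois, and take $\chi=1$. Let $\omega$ be the nontrivial quadratic character attached to the discriminant of $K$. Every $p$ with $\omega(p)=-1$ has a prime of degree one in $K$, since its Frobenius element is a transposition. By Dirichlet's theorem, each coprime residue class contains infinitely many products of one or two arbitrarily large such primes. This proves (ii).

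Suppose that $K$ is cyclic. By the Kronecker--Weber theorem, it corresponds to a computable character $\chi$ of order $[K:\Q]$. Dirichlet's theorem gives (ii). Let $S_0$ contain the ramified primes and those at which $c$ is not a unit or the $c_i$ and $\Lambda_i$ are not integral. If $p\notin S_0$ and $\chi(p)\ne1$, then $p$ is inert in $K$. A zero of $\psi$ modulo $p$ would then make all $\Lambda_i$ divisible by $p$, contradicting $\sum c_i\Lambda_i=1$. This proves (i).

If $\chi(-1)=-1$, then $K$ is imaginary quadratic. The two conjugate hyperplanes are disjoint, hence parallel, and (iii) follows.
\end{proof}

\paragraph*{The Slicing Theorem}
Let $\theta\in\Z[z]$ have degree one or two. For $\tau\in\Z$, the \emph{slice} $X_\tau$ is defined by $\varphi=0$ and $\theta=\tau$. A point of $X_\tau$ is \emph{smooth} if $\nabla\varphi$ and $\nabla\theta$ are linearly independent there.

\begin{definition}
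Let $\psi$ be as in Lemma~\ref{lem:character}. We call $(\theta,\psi)$ a \emph{slicing pair} if the following hold.
\begin{enumerate}
\item[(S1)] For $p$ outside a known finite set, if $\varphi$ and $\theta$ have a common zero modulo $p$, then $\psi$ has a zero modulo $p$.
\item[(S2)] For almost all $p$ and all $\tau\ne0$, the slice $X_\tau$ has a smooth $\Z_p$-point, provided that $p\nmid\tau$ or that $\psi$ has a zero over $\Z_p$.
\end{enumerate}
A sign $\eps$ is \emph{good} if, for almost all $\tau$ with $\eps\tau>0$, the slice $X_\tau$ has an integer point whenever it has smooth $\Z_p$-points for all $p$.
\end{definition}

\begin{theorem}[Slicing Theorem]\label{thm:slicing}
Let $(\theta,\psi)$ be a slicing pair with character $\chi$, and let $\eps$ be a good sign. Then the set $\eps\theta\ge0$ can be excluded. If $\chi(-1)=1$, or if both signs are good, then $\Z^n$ can be excluded.
\end{theorem}

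\begin{proof}
Enlarge $S_0$ by the primes omitted in (S1). For a finite set of primes $S\supset S_0$, consider the following condition.

\begin{quote}
$B(S,\eps)$: There are zeros $z_p\in\Z_p^n$ of $\varphi$, for $p\in S$, with $\tau_p=\theta(z_p)\ne0$, such that $\chi$ takes the value $1$ on $(\eps\tau_p/d)_{p\in S}$. Here $d=\prod_{p\in S}p^{v_p(\tau_p)}$.
\end{quote}
The tuple lies in $\prod_{p\in S}\Z_p^\times$, so it determines a residue class modulo the conductor, on which $\chi$ is evaluated.

\emph{The condition is decidable.} Since $\chi^6=1$, the value of $\chi$ depends only on the classes of the $\tau_p$ in the finite groups $\Q_p^\times/\Q_p^{\times6}$. Whether a given class occurs is a first-order question about $\Q_p$.

\emph{The condition is necessary.} Let $z$ be an integer zero with $\eps\theta(z)>0$, and take $z_p=z$. Then $\eps\theta(z)/d$ is a positive integer with no prime factor in $S$. By (S1) and Lemma~\ref{lem:character}(i), all its prime factors satisfy $\chi(p)=1$. So $B(S,\eps)$ holds. If instead $\theta(z)=0$, then $\chi(p)=1$ for all $p\notin S_0$, so $\chi$ is trivial. In this case Lemmas~\ref{lem:smooth} and~\ref{lem:dense} provide local zeros with $\theta\ne0$, and $B(S,\eps)$ holds again.

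\emph{The condition is sufficient for large $S$.} Let $S$ contain the primes omitted in (S2), and assume $B(S,\eps)$. The function $\theta$ is not constant on the hypersurface $\varphi=0$. Hence some $2\times2$ minor of $(\nabla\varphi,\nabla\theta)$ is not divisible by $\varphi$. By Lemmas~\ref{lem:smooth} and~\ref{lem:dense}, we may perturb each $z_p$ so that the two gradients are independent, without changing the class of $\tau_p$.

By the implicit function theorem, there is a multiple $M$ of the conductor, divisible by all $p\in S$ and by no other prime, with the following property: for $p\in S$, the slice $X_\tau$ has a smooth $\Z_p$-point whenever $\tau\equiv\tau_p\pmod{dM\Z_p}$. Let $k_0$ be the class of $(\eps\tau_p/d)_{p\in S}$ modulo $M$. Take a large $k$ from Lemma~\ref{lem:character}(ii) and put $\tau=\eps dk$. Then $X_\tau$ has smooth $\Z_p$-points for $p\in S$ by construction, and for $p\notin S$ by (S2). Since $\eps$ is good, $\varphi$ has an integer zero.

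To exclude the set $\eps\theta\ge0$, we therefore search for an $S$ for which $B(S,\eps)$ fails. If $\chi(-1)=1$, then $B(S,\eps)$ is equivalent to $B(S,-\eps)$, so the same search excludes $\Z^n$.
\end{proof}

\paragraph*{Slicing by a Hyperplane}
Write $\varphi$ as in Lemma~\ref{lem:fibering}. Let $t$ be an integer polynomial of degree one in $x$ such that the greatest common divisor of the test polynomials is $t^k$ for some $k\ge0$. We may assume that $t=ax_1+a_0$. Let $\psi$ be obtained from $\varphi$ by substituting $x_1=-a_0/a$.

\begin{lemma}\label{lem:hyperplane}
If $\psi$ is not constant, then $(t,\psi)$ is a slicing pair.
\end{lemma}

\begin{proof}
Condition (S1) holds for $p\nmid a$. For $p\nmid\tau$, condition (S2) is Lemma~\ref{lem:fix}(ii). Now let $p\mid\tau$.

If $\ess(\psi)\ge4$, then $\psi$ is not a product of linear factors over $\C$. It thus has a unique absolutely irreducible factor of degree at least two. This factor is simple and defined over $\Q$. For almost all $p$, the polynomial $\psi$ therefore has a zero modulo $p$ at which its gradient is nonzero modulo $p$. Hensel's lemma lifts it to a smooth point of $X_\tau$.

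If $\ess(\psi)\le3$, there are rational affine coordinates $(t,u_1,u_2,u_3,w)$ in which
\[
\varphi=t\,Q(t,u,w)+\psi(u),\qquad \deg Q\le2 .
\]
Let $P$ be the quadratic part of $Q$ in $w$. For $v\in\ker P$, the derivative $\partial_v\varphi$ lies in the span of $t,t^2,tu_1,tu_2,tu_3$. Nondegeneracy gives $\dim\ker P\le5$, so $P$ has rank at least $n-9\geq3$. For almost all $p$, our coordinates are coordinates over $\Z_p$, and $P$ has rank at least $3$ modulo $p$. Let $u$ be a zero of $\psi$ over $\Z_p$. By Lemma~\ref{lem:rank3}, $Q(\tau,u,\cdot)$ has a nonsingular zero, and this is a smooth point of $X_\tau$.
\end{proof}

\begin{proposition}\label{prop:irreducible}
If $C$ is irreducible over $\Q$, then $\Z^n$ can be excluded.
\end{proposition}

\begin{proof}
Here $h\ge2$, and the restriction of $\varphi$ to any rational hyperplane has degree three. By Lemma~\ref{lem:fix}(i), almost all slices are primitive fibrations. By Theorems~\ref{thm:fibration} and~\ref{thm:slicing} and Lemma~\ref{lem:hyperplane}, it suffices to choose $t$ so that almost all slices have a free direction. For a linear fibration there is nothing to do.

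For a quadric fibration, let $A_v=\partial_vA$ for $v\in\Q^h$. This form does not depend on $x$. We claim that $t$ can be chosen so that one of the following holds.
\begin{enumerate}
\item[(1)] The form $A$ depends only on $t$.
\item[(2)] For some $v$ parallel to the hyperplane $t=0$, the form $A_v$ is indefinite or has rank $1$ or $2$.
\end{enumerate}

If the fibration is not primitive, then $t$ is prescribed and $A$ has rank at most two on $t=0$. So $A_v$ has rank at most two for every parallel $v$, and (1) or (2) holds.

If the fibration is primitive, we may choose $t$ freely. If the $A_v$ span a space of dimension at most one, we can arrange (1). Otherwise this space contains a path of nonzero real forms from some form to its negative. The positive semidefinite and the negative semidefinite forms on the path are disjoint closed sets, so they cannot cover it. Hence $A_v$ is indefinite for some real $v$, and thus for some rational $v$. Choosing $t$ constant along $v$ gives (2).

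In case (1), Lemma~\ref{lem:constant}(ii) applies to almost all slices. In case (2), take $v$ primitive and let $G$ be a nonzero $5\times5$ minor of $A$ on the slice. If $G(x)\neq0$, then $A(x+uv)$ has rank at least $5$ for large $|u|$. By Lemma~\ref{lem:pencil}, it is indefinite for one sign of $u$. So $v$ is free by Lemma~\ref{lem:quadrics}(b).
\end{proof}

\section{Reducible Cubic Parts}\label{sec:reducible}

Now let $C$ be reducible. By Lemma~\ref{lem:fibering}, $\varphi$ is a quadric fibration with $h=1$ and $m=n-1\ge17$. Choose $t$ and $\psi$ as before Lemma~\ref{lem:hyperplane}, and let $t'$ be the linear part of $t$. We write
\[
C=t'E_2,\qquad A=A_0+tP .
\]
Here $E_2$ is a quadratic form, $P$ is its restriction to $\ker t'$, and $A_0$ is the quadratic part of $\psi$. Each slice $t=\tau$ is a quadratic equation. Any set on which $t$ has a computable bound at the zeros of $\varphi$ can therefore be excluded.

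\begin{lemma}\label{lem:twocases}
The set $\Z^n$ can be excluded, unless one of the following holds after changing the signs of $\varphi$ and $t$.
\begin{enumerate}
\item[(A)] The form $P$ is positive definite.
\item[(B)] We have $\psi=c(\lambda^2+D)$ with $c,D>0$ and $\deg\lambda=1$. The form $P$ is positive semidefinite, and its kernel is a line along which $\lambda$ is not constant.
\end{enumerate}
In case (B), the set $t\le0$ can be excluded.
\end{lemma}

\begin{proof}
If $P=0$, then $\varphi$ is a primitive fibration with constant form. It satisfies the Hasse principle by Lemma~\ref{lem:smooth}, Lemma~\ref{lem:constant}(ii) and Theorem~\ref{thm:fibration}. If $\psi$ is constant, then it is nonzero, and at each integer zero $t$ divides a fixed nonzero integer. So assume that $P\ne0$ and that $(t,\psi)$ is a slicing pair, with character $\chi$.

If $P$ is indefinite, both signs are good by Lemmas~\ref{lem:pencil} and~\ref{lem:quadrics}(b). If $\ker P\cap\ker A_0$ contains some $w\ne0$, then $\partial_w\varphi$ is a nonzero polynomial in $t$ alone, and both signs are good by Lemma~\ref{lem:quadrics}(a). If $P$ is definite, we are in case (A).

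There remains the case in which $P$ is semidefinite, $\ker P\ne0$ and $\ker P\cap\ker A_0=0$. By Lemma~\ref{lem:pencil}, one sign is good, and this suffices if $\chi(-1)=1$. Otherwise Lemma~\ref{lem:character}(iii) gives $\psi=c(\lambda^2+D)$. Then $\ker A_0$ is a hyperplane, so $\ker P$ is a line. Change the sign of $\varphi$ to make $c>0$, and then the sign of $t$ to make $P$ positive semidefinite. This is case (B). The form $A_0+tP$ is indefinite for $t<0$, so the negative sign is good.
\end{proof}

In case (A) we will not slice by $t$ again, so we are free to move the hyperplane $t=0$. This changes $\psi$ and $A_0$.

\begin{lemma}\label{lem:W}
In cases (A) and (B), after replacing $t$ in case (A) by a positive multiple of $t-\mu$ for a suitable $\mu\in\Q$, there is a five-dimensional rational subspace $W\subset\ker t'$ on which $P$ is positive definite and for which one of the following holds.
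\begin{enumerate}
\item[(W1)] The polynomial $\psi$ is constant along $W$.
\item[(W2)] The form $A_0$ is nondegenerate and vanishes on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (B), take any $W$ along which $\lambda$ is constant. In case (A), let $\mu_1\le\dots\le\mu_m$ be the roots of $\det(A_0+\mu P)$. They are real because $P$ is definite.

If $\mu_5<\mu_{m-4}$, choose a rational $\mu$ between them that is not a root. Then $A_0+\mu P$ is nondegenerate, with at least five positive and five negative squares. Since $m\ge17$, Meyer's theorem lets us split off five hyperbolic planes in turn. This gives (W2).

Otherwise $\mu=\mu_5$ has multiplicity at least $m-8>m/2$, so it is rational. The kernel of $A_0+\mu P$ has dimension at least $9$, and the new $\psi$ has degree at most one along it. It is constant along a subspace of dimension at least $8$, which gives (W1).
\end{proof}

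\paragraph*{Slicing by a Quadratic Function}
Let $e\in\Z^n$ be primitive with $t'(e)\ne0$. Take coordinates $z=(s,y)$ on $\Z^n$ with $e$ as the first basis vector. Then $(t,y)$ are rational affine coordinates. Let $R=R(y)$ be $\psi$ written in these coordinates, that is, the polynomial which is constant along $e$ and agrees with $\varphi$ on $t=0$. After multiplying $\varphi$ by a positive integer, we have
\begin{equation}\label{eq:tER}
\varphi=tE+R,\qquad E,R\in\Z[z].
\end{equation}
The quadratic part of $E$ is
\[
E_2=-\beta t^2+tL(y)+P(y),
\]
where $L$ is a linear form and $\beta$ has the sign opposite to that of $E_2(e)$.

\begin{proposition}\label{prop:E}
In cases (A) and (B), suppose that $R$ has degree two. Then $(E,R)$ is a slicing pair. Moreover:
\begin{enumerate}
\item[(i)] If $\beta>0$, both signs are good.
\item[(ii)] In case (B), suppose that $E=E'(y)-\alpha t$ with $\alpha>0$, where $E'$ is constant along $\ker P$. Then the negative sign is good.
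\end{enumerate}
\end{proposition}

\begin{proof}
Condition (S1) is clear from~\eqref{eq:tER}. For $J\ne0$, the slice $E=J$ is given by
\[
t=-R(y)/J,\qquad \Phi_J(y):=E\bigl(-R(y)/J,\,y\bigr)-J=0 .
\]
Its smooth points correspond to the nonsingular zeros of $\Phi_J$.

The quadratic part of $R$ vanishes on $W$. So for $w\in W$ we have $R(y+w)=R(y)+B_y(w)$, where $B_y(w)=\partial_wR(y)$ is a linear form in $w$. Hence $\Phi_J(y+w)$ has degree two in $w$, with quadratic part
\begin{equation}\label{eq:Ay}
P(w)-B_y(w)\left(\frac{\beta B_y(w)}{J^2}+\frac{L(w)}{J}\right).
\end{equation}
This differs from the nondegenerate form $P|_W$ by a form of rank at most two, so it has rank at least $3$ for every $y$.

\emph{Condition (S2).} Discard the finitely many $p$ for which $p=2$, or $(t,y)$ are not coordinates over $\Z_p$, or $P|_W$ degenerates modulo $p$. If $p\nmid J$, then~\eqref{eq:Ay} has rank at least $3$ modulo $p$, and Lemma~\ref{lem:rank3} gives a smooth point.

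Now let $p\mid J$, and let $y_0$ be a zero of $R$ over $\Z_p$. The form $B_{y_0}$ vanishes on a direct summand $W'$ of rank $4$ of the $\Z_p$-lattice of $W$, and $P|_{W'}$ has rank at least $3$ modulo $p$. By Lemma~\ref{lem:rank3}, the equation $E(0,y_0+w)=J$ has a nonsingular solution $w\in W'$. Since $R$ vanishes on $y_0+W'$, the point $(0,y_0+w)$ lies on the slice. It is a nonsingular zero of $\Phi_J$ along $W'$.

\emph{Good signs.} Suppose that the slice has smooth $\Z_p$-points $(t_p,y_p)$ for all $p$. Put $M=|J\,t'(e)|$. The coordinate $s$ of the point $(-R(y)/J,y)$ is $1/M$ times an integer polynomial in $y$. Choose an integer vector $y_0$ with $y_0\equiv y_p\pmod{M\Z_p}$ for all $p\mid M$. On substituting $y=y_0+M\tilde y$, both $s$ and $\Phi_J$ become integer polynomials in $\tilde y$, and $\Phi_J$ has nonsingular zeros over all $\Z_p$. Any integer zero $\tilde y$ gives an integer point of the slice.

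Take coordinates for $\tilde y$ whose last five run along $W$, and regard these five as the fiber variables. By~\eqref{eq:Ay}, the $3\times3$ minors have no common complex zero. In view of Theorem~\ref{thm:fibration}, it remains to check that the generic rank is $5$ and that there is a free direction.

Assume (W2), so that we are in (i). There is a base direction $v$ along which $B_y$ is not constant. Far out along any line in this direction, the form~\eqref{eq:Ay} takes a negative value, since $\beta>0$. It is positive definite on the hyperplane $\ker B_y$. So it is indefinite of rank $5$, and $v$ is free by Lemma~\ref{lem:quadrics}(b).

Assume (W1). Then~\eqref{eq:Ay} is the constant form $P|_W$. By Lemma~\ref{lem:constant}(i), it suffices to find a direction in $y$ along which $\Phi_J\to-\infty$. Such a direction is not in $W$, so it has a nonzero base component. In (i), take any rational direction on which the quadratic part of $R$ is nonzero. Then the term $-\beta R^2/J^2$ has degree four and dominates. In (ii), we have $\Phi_J=E'+\alpha R/J-J$. Along $\ker P$, the term $E'$ is constant and $R\to+\infty$. So $\Phi_J\to-\infty$ when $J<0$.
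\end{proof}

\paragraph*{The Remaining Cases}
In the cases not covered by Proposition~\ref{prop:E}, we show that the zeros lie on finitely many quadrics.

\begin{proposition}\label{prop:reducible}
If $C$ is reducible over $\Q$, then $\Z^n$ can be excluded.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:twocases} and~\ref{lem:W}, we may assume that we are in case (A) or (B) and that $W$ is given. We distinguish three cases according to $E_2$.

\emph{Case 1: $E_2$ takes a negative value.} Choose $e$ with $E_2(e)<0$. Then $t'(e)\ne0$, since $P$ is positive semidefinite, and $\beta>0$. If $R$ has degree two, apply Proposition~\ref{prop:E}(i) and Theorem~\ref{thm:slicing}.

Otherwise $\deg R\le1$, and we are in case (A). At a zero with $|t|\ge1$ we have $|E|=|R|/|t|\ll(1+|y|)/|t|$. Since $P$ is definite, also $|y|^2\ll|E|+t^2$. Thus $|y|\ll|t|$, and $E$ is bounded. For each of the finitely many integer values $J$ of $E$, the system $E=J$, $Jt+R=0$ consists of a quadratic and a linear equation. The slice $t=0$ is a quadratic equation as well.

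\emph{Case 2: $E_2$ is positive semidefinite, in case (A).} If $E_2$ is definite, then $|t|\,|E|=|R|\ll1+|y|^2$ shows that $t$ is bounded on the zeros.

Otherwise let $e$ span $\ker E_2$, which is a line transversal to $\ker t'$. Then $E=E'(y)-\alpha t$, where $E'$ has positive definite quadratic part. At a zero with $|t|$ large, we have
\[
|E'(y)-\alpha t|\ll(1+|y|^2)/|t| .
\]
This gives $|y|^2\ll|t|$, so $E$ is bounded. The slices with $|t|$ small are quadratic equations. Now fix an integer value $J$ of $E$. If $\alpha\ne0$, substituting $t=(E'(y)-J)/\alpha$ in $Jt+R=0$ gives a quadratic equation in $y$, together with a congruence expressing that $s$ is an integer. If $\alpha=0$, then $E'(y)=J$ leaves finitely many $y$, and for each of them $\varphi$ is linear in $t$.

\emph{Case 3: $E_2$ is positive semidefinite, in case (B).} By Lemma~\ref{lem:twocases}, only the zeros with $t>0$ have to be excluded. At these zeros $E=-R/t<0$.

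Semidefiniteness gives $\ker P\subset\ker E_2$. Take rational coordinates $(t,\lambda,w)$ with $\ker P$ as the $\lambda$-axis. Then $E_2$ does not involve $\lambda$. Translating $w$ and $\lambda$ by multiples of $t$, we complete the squares and obtain
\[
\varphi=t\bigl(\gamma t^2-\alpha t+E'(w)\bigr)+c(\lambda^2+D),
\]
where $\gamma\ge0$ and $E'$ has positive definite quadratic part. Let $e$ span the new $t$-axis, so that this is the decomposition~\eqref{eq:tER}, up to a positive factor.

If $\gamma>0$, then $E<0$ bounds $t$. If $\gamma=0$ and $\alpha\le0$, then $E<0$ and $t>0$ bound $w$. This leaves finitely many values of $w$, and for each of them $\varphi$ is quadratic in $(t,\lambda)$. If $\gamma=0$ and $\alpha>0$, then Proposition~\ref{prop:E}(ii) and Theorem~\ref{thm:slicing} exclude the set $E\le0$.
\end{proof}

\section{Twenty-Two Unknowns in $\Z$}\label{sec:final}

We can now prove the results stated in the introduction.

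\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
If $\varphi$ factors over $\Q$, apply Theorem~\ref{thm:siegel} to its factors. Otherwise Proposition~\ref{prop:irreducible} or Proposition~\ref{prop:reducible} excludes $\Z^n$. The case distinctions in their proofs require only linear algebra, factorization of polynomials, signatures of rational forms, and searches for rational vectors that are known to exist. So the excluding procedure can be computed from the input. Run it in parallel with a search for an integer zero. Exactly one of the two halts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:siegel} and a unimodular substitution, we may assume that $\varphi$ is a nondegenerate cubic polynomial in $n\ge22$ unknowns. We run three searches in parallel. The first looks for an integer zero. The second looks for a modulus for which $\varphi$ has no zero. The third looks for a six-dimensional rational subspace on which the cubic part $C$ vanishes.

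If neither of the first two searches succeeds, then $h(C)\le16$ by Theorem~\ref{thm:DL}. So $C$ vanishes on a rational subspace of dimension $n-16\ge6$, and the third search succeeds. Theorem~\ref{thm:subspace} then gives the answer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reduction}]
Given a cubic polynomial $\varphi$, compute $\ess(\varphi)$. If it is at least $22$, apply Theorem~\ref{thm:main}. Otherwise rewrite $\varphi$ in at most $21$ unknowns. A universal pair $(\nu,3)_\Z$ would give a cubic representation of a nonrecursive set, so the cubic problem would be unsolvable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Suppose that $F$ exists. For $a_0\in\N$, let
\[
\varphi_{a_0}(a_1,\dots,a_{22},z)=F(a_0,a_1,\dots,a_{22},z).
\]
This polynomial has an integer zero if and only if $a_0\in\mathcal A$. All its integer zeros have $a_1=\dots=a_{22}=0$.

Let $a_0\in\mathcal A$, and let $v$ be an integer vector with $\partial_v\varphi_{a_0}=0$. Adding $v$ to a zero gives another zero, so the first $22$ coordinates of $v$ vanish. Hence $\ess(\varphi_{a_0})\ge22$.

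We can now decide $\mathcal A$. If $\ess(\varphi_{a_0})<22$, then $a_0\notin\mathcal A$. Otherwise apply Theorem~\ref{thm:main}. This contradicts the choice of $\mathcal A$. On the other hand, degree four suffices for every recursively enumerable set, by the DPRM theorem and Skolem's reduction.
\end{proof}

\begin{remark}
The number $22$ is $16+6$, where $16$ comes from Theorem~\ref{thm:DL}. If one uses Bernert's theorem~\cite{Bernert} in its place, the same proofs give Theorem~\ref{thm:main} and its corollaries with $22$ and $21$ replaced by $19$ and $18$.
\end{remark}

\section{Conclusion}

Hilbert's Tenth Problem has a positive answer in degree three once the equation has enough essential unknowns. Additional unknowns lower the degree of a Diophantine representation to four, and for sets of integer tuples they cannot lower it further. The algorithm uses three kinds of evidence for unsolvability: congruences, a character of order at most three, and reductions to finitely many quadratic equations.

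\paragraph*{Outlook}
Cubic equations in few essential unknowns remain open, and they include famous problems such as sums of three cubes. For the same reason, we have not ruled out a universal pair $(\nu,3)_\Z$ for subsets of $\N$. Corollary~\ref{cor:reduction} only confines the difficulty to $21$ unknowns. Our proof also makes essential use of negative values of the unknowns, so it does not apply to cubic equations over $\N$. Finally, the algorithm relies on unbounded searches, and it would be interesting to bound the size of the smallest solution explicitly.

\begin{thebibliography}{99}

\bibitem{BC} A. Baker and J. Coates. Integer points on curves of genus 1. \emph{Proc. Cambridge Philos. Soc.} 67 (1970).

\bibitem{BD} J. Bayer and M. David. A formal proof of complexity bounds on Diophantine equations. In \emph{ITP 2025}, LIPIcs 352. arXiv:2505.16963.

\bibitem{BDHMS} J. Bayer, M. David, M. Ha{\ss}ler, Yu. Matiyasevich and D. Schleicher. Diophantine equations over $\Z$: universal bounds and parallel formalization. arXiv:2506.20909.

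\bibitem{Bernert} C. Bernert. Small solutions to homogeneous and inhomogeneous cubic equations. Preprint, 2023.

\bibitem{Cohen} P. J. Cohen. Decision procedures for real and $p$-adic fields. \emph{Comm. Pure Appl. Math.} 22 (1969).

\bibitem{CTH} J.-L. Colliot-Th\'el\`ene and D. Harari. Approximation forte en famille. \emph{J. Reine Angew. Math.} 710 (2016).

\bibitem{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu. Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms. \emph{Compositio Math.} 145 (2009).

\bibitem{DL} H. Davenport and D. J. Lewis. Non-homogeneous cubic equations. \emph{J. London Math. Soc.} 39 (1964).

\bibitem{Grechuk} B. Grechuk. Cubic Diophantine equations: integer solutions beyond direct search. arXiv:2612.06358.

\bibitem{GR} B. Grechuk and A. Ratcliffe. On the shortest open cubic equations. arXiv:2603.29831.

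\bibitem{GS} F. Grunewald and D. Segal. How to solve a quadratic equation in integers. \emph{Math. Proc. Cambridge Philos. Soc.} 89 (1981).

\bibitem{Jones} J. P. Jones. Universal Diophantine equation. \emph{J. Symbolic Logic} 47 (1982).

\bibitem{LW} S. Lang and A. Weil. Number of points of varieties in finite fields. \emph{Amer. J. Math.} 76 (1954).

\bibitem{Mat} Yu. Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.

\bibitem{Serre} J.-P. Serre. \emph{A Course in Arithmetic}. Springer, 1973.

\bibitem{Siegel} C. L. Siegel. Zur Theorie der quadratischen Formen. \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1972), 21--46.

\bibitem{Skolem} T. Skolem. \emph{Diophantische Gleichungen}. Springer, 1938.

\bibitem{Sun11} Z.-W. Sun. Further results on Hilbert's tenth problem. \emph{Sci. China Math.} 64 (2021).

\bibitem{Sun9} Z.-W. Sun. On Hilbert's tenth problem over the integers with few unknowns. arXiv:2609.01594.

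\bibitem{SunQ} Z.-W. Sun. 27 unknowns for Hilbert's tenth problem over the rationals. arXiv:2610.20691.

\bibitem{W60} G. L. Watson. Quadratic Diophantine equations. \emph{Philos. Trans. Roy. Soc. London Ser. A} 253 (1960).

\bibitem{W65} G. L. Watson. Cubic Diophantine equations: a supplementary congruence condition. \emph{Mathematika} 12 (1965).

\bibitem{W67} G. L. Watson. Non-homogeneous cubic equations. \emph{Proc. London Math. Soc.} (3) 17 (1967).

\bibitem{W70} G. L. Watson. Cubic Diophantine equations with reducible cubic part. \emph{Proc. London Math. Soc.} (3) 21 (1970).

\end{thebibliography}

\end{document}
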